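\documentclass{llncs}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbf{E}}

\begin{document}
\mainmatter

\title{Tight Time and Space Bounds for\\ Fast Reversible Simulation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We improve the upper and lower bounds on the reversible simulation of an
irreversible computation with time $T$ and work space $S$. In the tradeoff
of Buhrman, Tromp and Vit\'anyi, the exponent $T/2^k$ can be replaced by
about its square root. Our main result is that at the fast end of the
tradeoff Bennett's method is optimal. Every general simulation in time
$T^{3/2-\epsilon}$ needs space $\Omega(S\log T)$, and the least possible
product of time and space is $TS\,2^{(2+o(1))\sqrt{\log T}}$. In particular,
almost linear time and almost linear space cannot be achieved together. The
lower bounds hold for ordinary multitape Turing machines with a read-only
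input tape. They use no oracle, no unproved assumption, and no restriction
on how the reversible machine works.
\end{abstract}

\section{Introduction}
Erasing information releases heat \cite{La61}. A computer can avoid this cost
by making only steps that can be undone, but it must then either keep the data
it no longer needs or remove them by further computation. The first choice
costs space and the second costs time. We determine how much of this overhead
is unavoidable when the computation has to remain fast.

{\bf Related Work:}
Let the irreversible computation use time $T$ and space $S$, and its
reversible simulation time $T'$ and space $S'$. Recording the history gives
$T',S'=O(T)$ \cite{Be73}. Bennett's checkpointing method \cite{Be89,LS90}
gives $T'=O(T^{1+\epsilon})$ and $S'=O(S\log T)$. Lange, McKenzie and Tapp
\cite{LMT00} obtain $S'=O(S)$ with $T'=2^{O(S)}$. Buhrman, Tromp and
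Vit\'anyi \cite{BTV01} combine the last two methods into the tradeoff
\begin{equation}\label{eq.btv}
 T'=S\,3^k\,2^{O(T/2^k)},\qquad S'=O((k+1)S),\qquad 0\le k\le\log T,
\end{equation}
and Williams \cite{W00} independently found a similar one. The lower bound in
\cite{BTV01} is an additive $\log T$ in space. The main open problem there is
to improve both bounds, and especially to decide whether time and space can
both be almost linear.

Bennett's method is a strategy in a pebble game, whose space and time
requirements were found by Li, Tromp and Vit\'anyi \cite{LTV98} and by Knill
\cite{Kn95}. In \cite{LTV98} it is conjectured that every sufficiently fast
simulation, say one in at most square time, is in essence a play of this game.
Frank and Ammer \cite{FA17} conjecture that Bennett's method minimizes $T'S'$.
They prove $S'=\Omega(S\log(T/S))$ for linear time simulation relative to an
oracle, and also when the oracle is replaced by a random access input that the
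machine has no time to read in full. For ordinary machines, even the
possibility of $T'=O(T)$ with $S'=O(S)$ is listed as open in \cite{CDKSW26}.

{\bf Results:}
We first lower the exponent in (\ref{eq.btv}), by a short application of the
square-root space simulation of Williams \cite{W25}.

(a) With $m=\lceil T/2^k\rceil$, time $T'=S\,3^k\,2^{O(\sqrt{m\log 2m})}$ and
space $S'=O((k+1)S)$ suffice.

Most of the paper concerns lower bounds. For each easily computed $S$ with
$\log n\le S\le n^{o(1)}$ we give a language that has irreversible time
$T=\Theta(n)$ and space $O(S)$. From any fast reversible machine for this
language we extract a play of the pebble game. This gives the following.

(b) If $T'\le T^{3/2-\epsilon}$ then $S'=\Omega(S\log T)$, as conjectured in
\cite{LTV98}. For $S=\log n$ this is quadratic space, so no general simulation
is almost linear in both resources.

(c) Linear time needs space $T^{\Omega(1)}$, and time $T(\log T)^{O(1)}$ needs
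space $T^{\Omega(1/\log\log T)}$. Bennett's method matches both bounds up to
the constant in the exponent.

(d) Always $T'S'\ge TS\,2^{(2-o(1))\sqrt{\log T}}$. Bennett's method matches
this, including the constant $2$. Thus the conjecture of \cite{FA17} holds up
to the $o(1)$ term.

{\bf Main open problem:}
Our lower bounds use sublinear space, where as usual the read-only input is
not counted. They do not exclude a better simulation that works only for
$S\ge n$. That case remains open, as does the extension of (b) beyond time
$T^{3/2}$.

\section{Reversible Turing Machines}
A machine has a fixed number of one-dimensional work tapes and a read-only
input tape with one two-way head. The input length is $n$. Space counts work
tape squares, and we assume $\log n\le S\le T$ and $n\le T\le 2^{O(S)}$. A
{\em configuration} consists of the state, the work tape contents and all head
positions. Logarithms are binary, and $[q]=\{0,\ldots,q-1\}$.

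We use the rule format of \cite{Be73,BTV01}. On each tape, a rule either reads
and rewrites the scanned square (leaving an input symbol unchanged), or shifts
the head without reading. A machine is {\em reversible} if no two rules
overlap in domain or in range. The lower bound needs just one consequence of
this: inverting all rules of a reversible machine $M$ gives a deterministic
machine $M^{-1}$ that retraces the computations of $M$.

In the upper bounds, $T$, $S$ and the tradeoff parameters are supplied to the
simulator, and a machine that has halted is regarded as idling.

\section{Time Parsimonious Simulation}
This section collects known facts in the form in which we need them.

\subsection{Reversible Pebbling}
The game is played on nodes $0,1,2,\ldots$ Node $0$ carries a permanent pebble,
which is not counted, and the other nodes start empty. A move {\em toggles} a
node, that is, pebbles or unpebbles it. It is allowed only if the preceding
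node is pebbled.

\begin{lemma}[\cite{Be89,LTV98,Kn95}]\label{lem.game}
(i) A play with $p$ pebbles reaches no node beyond $2^p-1$.

(ii) If node $a$ is pebbled and $a+1,\ldots,a+d-1$ are empty, then node $a+d$
can be toggled, with no other net change, in at most $3d^2$ moves using
$\lceil\log d\rceil$ auxiliary pebbles.

(iii) If a play with $p$ pebbles reaches node $N$ within $2^{j-2}N$ moves,
where $j\ge0$ is an integer, then $(p+1)^j\ge N/2$.
\end{lemma}
\begin{proof}
Part (i) is proved in \cite{LTV98}. For (ii), recursively toggle the midpoint,
the endpoint, and the midpoint again. This takes at most
$3^{\lceil\log d\rceil}$ moves.

For (iii), let $F(N,p)$ be the least number of moves that leave only node $N$
pebbled, using $p$ pebbles. Knill \cite[Theorem 2.1]{Kn95} proves that
$F(1,p)=1$, that $F(N,1)=\infty$ for $N\ge2$, and that otherwise
\[ F(N,p)=\min_{1\le x<N}\{F(x,p)+F(x,p-1)+F(N-x,p-1)\}. \]
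It follows by induction on $N$ that $F(N,p)\ge2^j(N-\binom{p+j-1}{j})$ for all
$j\ge0$. The cases $j=0$, $N=1$ and $p=1$ are immediate. Otherwise the first
two terms sum to at least $2F(x,p)\ge 2^j(x-\binom{p+j-2}{j-1})$, and the third
is at least $2^j(N-x-\binom{p+j-2}{j})$.

Stop the given play when it first pebbles $N$, and undo all earlier moves.
This shows $F(N,p+1)\le2^{j-1}N$. Hence $N/2\le\binom{p+j}{j}\le(p+1)^j$.
\qed
\end{proof}

\subsection{Algorithm}
A {\em checkpoint} is a configuration of the simulated machine, written in
$O(S)$ bits. An {\em $m$-bridge} is a reversible procedure that starts with a
checkpoint on top of a stack tape and the input head at the position recorded
in it. It pushes the checkpoint $m$ steps later, moves the input head to the
new position, and leaves its scratch tapes clean.

\begin{lemma}[\cite{Be89}]\label{lem.bennett}
Suppose there is an $m$-bridge with time $t$ and space $O(S)$. If $b\ge2$ and
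$b^km\ge T$, then there is a reversible simulation in time
$O((2b-1)^k(t+m+S))$ and space $O((kb+1)S)$.
\end{lemma}
\begin{proof}
We recall the construction in order to account for the input head. A
$b^im$-bridge calls the $b^{i-1}m$-bridge $b$ times, pushing $C_1,\ldots,C_b$.
It returns the input head to the position in $C_{b-1}$, sets $C_b$ aside on a
second stack, and undoes the first $b-1$ calls. Then it brings back $C_b$ and
moves the input head to the position in $C_b$. The head travels between
recorded positions by a reversible counting loop. So the times satisfy
$t_0=t$ and $t_i\le(2b-1)t_{i-1}+O(bS+b^im)$. Divide by $(2b-1)^i$ and sum,
using $b/(2b-1)\le2/3$. Each level stores $O(b)$ checkpoints and a loop
counter. Finally copy the answer and undo the whole computation.
\qed
\end{proof}

For $m\le S$, a history tape gives an $m$-bridge with time and space $O(S)$.
Bennett's method is Lemma~\ref{lem.bennett} with this bridge and $m=S$.

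\section{Space Parsimonious Simulation}
The bridge in \cite{BTV01} searches the configuration tree of the simulated
machine to depth $m$. We first replace that machine by one with far fewer
configurations. Two published theorems are used.
\begin{itemize}
\item Williams \cite{W25}, building on Cook and Mertz \cite{CM24}: for
$t(n)\ge n$, a language decided by a multitape machine in time $t$ is
decidable in space $O(\sqrt{t\log t})$.
\item Lange, McKenzie and Tapp \cite{LMT00}: a deterministic machine that
decides its input $z$ within space $s\ge\log|z|$ can be simulated by a halting
reversible machine in space $O(s)$, and therefore in time $2^{O(s)}$.
\end{itemize}

\begin{lemma}\label{lem.bridge}
For $1\le m\le T$ there is an $m$-bridge with space $O(S)$ and time
$S\,2^{O(\sqrt{m\log 2m})}$.
\end{lemma}
\begin{proof}
We may assume $m>S$. The {\em result} of $m$ steps is the new checkpoint, with
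the input head position given relative to the old one. Let $z$ consist of $m$
in unary, the old checkpoint, the $2m+1$ input squares around the head (padded
at the ends of the input), and a unary index $i=O(S)$. Then $|z|=\Theta(m)$.
Direct simulation computes bit $i$ of the result from $z$ in linear time and
space $O(S)$. By the first theorem, this bit is also computable in space
$O(\sqrt{m\log m})$. Apply the second theorem to whichever machine has the
smaller space bound. We obtain a reversible machine with space $O(S)$ and time
$2^{O(\sqrt{m\log m})}$.

We run this machine without writing down $z$, keeping its position on $z$ in a
counter. To serve a reading step, fetch the symbol from the checkpoint or the
input tape, perform the step, and undo the fetch. This is possible because a
reading step does not change the position on $z$. It costs $m^{O(1)}$ time and
$O(\log m)$ space. For each $i$, run the machine, copy its answer to the stack,
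and run it backwards. Finally add the old head position to the relative one,
and move the input head.
\qed
\end{proof}

\section{The Tradeoff Simulation}
\begin{theorem}\label{theo.ub}
Let $0\le k\le\log T$ and $m=\lceil T/2^k\rceil$. Every computation with time
$T$ and space $S$ has a reversible simulation with
\[ T'=S\,3^k\,2^{O(\sqrt{m\log 2m})},\qquad S'=O((k+1)S). \]
\end{theorem}
\begin{proof}
Use the bridge of Lemma~\ref{lem.bridge} in Lemma~\ref{lem.bennett}, with
$b=2$.
\qed
\end{proof}

For $m\le S$ the history bridge is already as good, and for $m\ge S^2/\log S$
so is the bound $2^{O(S)}$ of \cite{LMT00}. The gain lies between these
values. For example, if $T=S^{3/2}$, then the time of a linear space
simulation drops from $2^{O(S)}$ to $2^{O(S^{3/4}\sqrt{\log S})}$. Taking
$k=0$ in general gives:

\begin{corollary}
If $T=o(S^2/\log S)$, then space $O(S)$ and time $2^{o(S)}$ suffice for
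reversible simulation.
\end{corollary}

\section{Lower Bound on Reversible Simulation}
Fix a function $S=S(n)$ with $\log n\le S\le n^{o(1)}$ that is computable in
time $O(n)$ and space $O(S)$.

\begin{theorem}\label{theo.lb}
There is a language $L$, decidable irreversibly in time $O(n)$ and space
$O(S)$, with the following properties. Let a reversible machine $M$ decide $L$
in worst-case time $T'=\tau n$ and space $S'$. Fix $\epsilon>0$, and let $n$ be
sufficiently large.

(i) If $D=\tau(S+S')$ is at most $n^{1/50}$, then some play of the pebble game
reaches a node $N_0\ge n/D^{49}$ with $O(S'/S)$ pebbles and $O(\tau N_0)$ moves.

(ii) If $T'\le n^{3/2-\epsilon}$, then $S'=\Omega(S\log n)$.

\noindent The implied constants may depend on $M$ and $\epsilon$.
\end{theorem}

We start from the idea of Frank and Ammer \cite{FA17}. The machine has to
follow a chain of addresses through random tables. Run it forwards or backwards
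from some configuration. If it uses an address without first looking it up,
then the configuration must contain that address, and we count a pebble.

On a tape this argument fails, because the head reads every entry that it
passes, and the machine can compute with all of them. We therefore encode each
entry so that passing it is cheap but learning its value is expensive. The time
spent at an entry then takes the place of an oracle query. Replacing entries by
two-party problems is the idea of lifting \cite{RM99}, and charging for head
travel is the crossing sequence method \cite{Co66}. A further difficulty is
that the work on an entry can be split up and interleaved with other work, so
that no single step is a query. Section~\ref{sect.extract} deals with this.

\subsection{Locks}
Let $q$ be a power of two, $w\ge1$, $s=w\log q$, and $G=\{0,1\}^s=[q]^w$. A
{\em lock} is a pair $(X,Y)$ of $\ell$-bit strings with a value $g(X,Y)\in G$.
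We use two types. For both, the value of a uniformly random lock is uniform.

\begin{description}
\item[Product lock:] $X$ and $Y$ consist of words $X_0,\ldots,X_q$ and
$Y_0,\ldots,Y_q$ in $G$, so $\ell=(q+1)s$. With bitwise operations,
$g=X_0\oplus Y_0\oplus\bigoplus_{j=1}^q(X_j\wedge Y_j)$.
\item[Pointer lock:] Put $Q=q^{12}$. There are $w$ chains. Each consists of
tables $\varphi_1,\ldots,\varphi_q:[Q]\to[Q]$, the odd ones stored in $X$ and
the even ones in $Y$, so $\ell=6sq^{13}$. With $y_0=0$ and
$y_j=\varphi_j(y_{j-1})$, the chain contributes the coordinate $y_q\bmod q$ of
$g$.
\end{description}

Either type can be evaluated irreversibly in time $O(q\ell)$ and space $O(s)$,
by $O(q)$ passes over $X$ and $Y$. For a pointer lock, each pass advances all
$w$ pointers.

Fix a number $B$. A {\em question} to a lock is a function of $X$ alone or of
$Y$ alone, with at most $2^B$ possible answers. A {\em strategy} asks a bounded
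number of questions, deterministically and adaptively. Its {\em history} $H$
lists the questions and answers. For a uniformly random lock put
\[ \lambda(v)=|G|\Pr[g=v\mid H]. \]
Then $\E|\lambda(v)-1|\le2$ is the $L_1$ distance between the distribution of
$H$ and its distribution conditional on $g=v$. The lock is {\em $r$-resistant}
if $\E|\lambda(v)-1|\le1/q$ for every $v\in G$ and every strategy with at most
$r$ questions.

\begin{lemma}\label{lem.lock}
Let $q$ be sufficiently large and $B,s\le q/12$. The product lock is
$\lfloor q/(3B)\rfloor$-resistant, and the pointer lock is $(q-1)$-resistant.
\end{lemma}
\begin{proof}
The locks consistent with a given history form a rectangle, that is, a product
of a set of $X$'s and a set of $Y$'s.

{\em Product lock.} Let $\chi$ be a nontrivial character of $G$. Up to signs
depending on one side only, $\chi(g)$ is $-1$ raised to an inner product of at
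least $q$ bits. By Lindsey's lemma (see \cite{CG88}),
$|\E[1_A\,\chi(g)]|\le2^{-q/2}$ for every rectangle $A$. We have
$|G|\,1_{g=v}-1=\sum_{\chi\ne1}\chi(v)\chi(g)$, and there are at most $2^{rB}$
histories. Hence $\E|\lambda(v)-1|\le2^{rB+s-q/2}\le2^{-q/12}\le1/q$.

{\em Pointer lock.} We follow the argument of Nisan and Wigderson \cite{NW93}.
First consider one chain, and pad the strategy to exactly $q-1$ questions.
After answer $j$ also reveal $y_j$, and let $H_j$ be everything revealed so
far. Given $H_j$, the two sides are independent. Let $e_j$ be the expected
$L_1$ distance from uniform of $y_j$ given $H_{j-1}$. Then $e_1=0$.

Suppose $\varphi_j$ lies in $X$; the other case is symmetric. Let $a$ be answer
$j$ if it comes from $Y$, and empty otherwise. For $y\in[Q]$ let $d(y)\in[0,2]$
be the $L_1$ distance from uniform of $\varphi_{j+1}(y)$ given $(H_{j-1},a)$.
Given $H_{j-1}$, the pair $(a,\varphi_{j+1})$ depends only on $Y$, while $y_j$
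and any answer from $X$ depend only on $X$. Therefore
\[ e_{j+1}=\E\,d(y_j)\le e_j+\frac1Q\sum_{y}\E\,d(y). \]
The entries of $\varphi_{j+1}$ are independent, so their mutual informations
with $(H_{j-1},a)$ sum to at most its entropy, which is at most
$q(B+\log Q)\le q^2$. By the inequalities of Pinsker and Jensen, the last term
above is at most $\sqrt{2q^2/Q}$. Thus $e_q\le2q^{-4}$. It follows that
conditioning on any one value of $y_q\bmod q$ changes the distribution of the
history by at most $q\,e_q\le2q^{-3}$ in $L_1$ distance.

For $w$ chains, impose the $w$ conditions one at a time. At each step the other
chains are independent of the current one and can be fixed. The total change is
at most $2wq^{-3}\le1/q$.
\qed
\end{proof}

We also need the standard fact that interleaving independent games does not
help the player (compare \cite{MPR07}).

\begin{lemma}\label{lem.product}
Let $\xi_1,\xi_2,\ldots$ be finitely many independent finite random variables,
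each with a set of allowed questions, which are functions of that variable.
Let $H_a$ be the part of the history that concerns $\xi_a$, and let
$\psi_a(\xi_a,H_a)\ge0$ be bounded. If $\E\psi_a\le v_a$ for every strategy
that questions only $\xi_a$, then $\E\prod_a\psi_a\le\prod_av_a$ for every
strategy.
\end{lemma}
\begin{proof}
Let $W_a(H_a)$ be the supremum of the conditional expectation of $\psi_a$ over
all ways of continuing $H_a$ on $\xi_a$ alone, stopping included. Given the
full history, the $\xi_a$ are independent, and each is conditioned only on the
answers in $H_a$. So no question increases $\prod_aW_a(H_a)$ in expectation.
Initially this product is at most $\prod_av_a$. At the end it is at least the
conditional expectation of $\prod_a\psi_a$.
\qed
\end{proof}

\subsection{The Language}
A well-formed input of length $n$ starts with a header giving a lock type and
the numbers $N,q,w$ in binary, where $s=w\log q\le1001S(n)$. Then come $N$
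{\em layers}, each with $w$ {\em columns} of $q$ locks. A lock is written as
$X\#^\ell Y\#^\ell$, and the rest of the input is filled with $\#$. An address
$u=(u_1,\ldots,u_w)\in G$ selects one lock in each column. Layer $i$ defines the
function
\[ f_i(u)=\bigoplus_{c=1}^w
   g(\mbox{lock $u_c$ in column $c$ of layer $i$}). \]
The language $L$ consists of the well-formed inputs with
$f_N(\cdots f_1(0)\cdots)=0$.

An irreversible machine checks the format by counting, and then works from left
to right. In each column it skips $q-1$ locks and evaluates one. This takes
time $O(q\ell)$, which is linear in the length of the column. So $L$ is
decidable in time $O(n)$ and space $O(S)$. Because of the format check, every
machine for $L$ has $\tau\ge1$.

For a uniformly random layer, the values $f_i(u)$ are uniform and pairwise
independent, since distinct addresses select different locks in some column.

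Let $M$ be as in Theorem~\ref{theo.lb}. Choose $B=O(S'+\log n)$ so that $B$
bits encode any configuration within space $S'$, as well as a failure symbol.
We fix $n$ and a header such that, for a constant $0<\gamma\le1/2$, the locks
are $r$-resistant and
\begin{equation}\label{eq.par}
 s\ge1000S,\qquad n^{\Omega(1)}\le N\le2^{\gamma s/500},\qquad
 R:=\frac{2T'}{\ell wr}\le\frac{q^{1-\gamma}N}{2}.
\end{equation}
We also assume that $T'\le n^2$ and that $q$ and $r$ tend to infinity with $n$.
The parameters are chosen in Section~\ref{sect.analysis}. All estimates below
are for large $n$.

Call the fields $X$ and $Y$ of the locks {\em rooms}. A run is divided into
{\em visits}. The first begins when the input head is first in a room, and a
new one begins whenever the head enters a room other than the last one it was
in. Rooms are $\ell$ squares apart, so a run of $M$ has at most
$T'/\ell+1\le Rwr$ visits.

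The configuration at the end of a visit is determined by the configuration at
its start and the contents of one room. A visit is therefore a question. For
each configuration $\sigma$, running $M$ or $M^{-1}$ from $\sigma$ is a
strategy. (We stop it after $T'$ questions. If a visit never ends or exceeds
space $S'$, the answer is the failure symbol and the strategy stops.)

Let $I$ be a sequence of questions, and let $\nu_c$ count those to lock $u_c$
in column $c$ of layer $i$. The {\em work} of $I$ on address $u$ in layer $i$
is
\[ \mu_i(I,u)=\frac1w\sum_{c=1}^w\min\{1,\nu_c/r\}. \]
Work is monotone and subadditive in $I$, and one question adds at most
$1/(wr)$. The next lemma says that doing half of the work reveals almost
nothing. It is an amplification argument of the kind studied in \cite{MPR07}.

\begin{lemma}\label{lem.blind}
Let a strategy question a uniformly random layer $i$, and fix $u,v\in G$. If
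every final history $H$ in a set $\mathcal H$ has $\mu_i(H,u)\le1/2$, then
\[ \Pr[\mathcal H\mid f_i(u)=v]\le\Pr[\mathcal H]+2^{-s/3}. \]
\end{lemma}
\begin{proof}
Put $\Lambda=|G|\Pr[f_i(u)=v\mid H]$. The difference of the two probabilities
is $\E[1_{\mathcal H}(\Lambda-1)]$. Let $\lambda_c$ be the function $\lambda$
of the lock that $u$ selects in column $c$. Given $H$, the locks are
independent. So $\Lambda=\E_z\prod_c\lambda_c(z_c)$, where $z$ is uniform among
the tuples in $G^w$ with $z_1\oplus\cdots\oplus z_w=v$. Any $w-1$ of the $z_c$
are independent and uniform, and $\lambda_c-1$ averages to zero over $G$.
Expanding the product gives
\[ \Lambda-1=\E_z\prod_c(\lambda_c(z_c)-1). \]
For $H\in\mathcal H$ there is a set $K$ of at least $w/2$ columns with
$\nu_c<r$. Fix $z$ and $K$, and apply Lemma~\ref{lem.product} to the locks. For
$c\in K$ use $\psi_c=|\lambda_c(z_c)-1|\,1_{\nu_c<r}$, which has bound $1/q$ by
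resistance. For $c\notin K$ use $\psi_c=|\lambda_c(z_c)-1|$, which has bound
$2$. For unselected locks use the constant $1$. Summing over $K$ and averaging
over $z$, we get
$\E[1_{\mathcal H}|\Lambda-1|]\le4^wq^{-w/2}\le2^{-s/3}$.
\qed
\end{proof}

\subsection{A Hard Input}
Put $x_1=x_{N+1}=0$ and choose $x_2,\ldots,x_N\in G$ uniformly and
independently. Then choose the layers independently, each uniformly subject to
$f_i(x_i)=x_{i+1}$. The resulting input is in $L$. Write
$\mu_i(I)=\mu_i(I,x_i)$, and put $\alpha=1/22$.

\begin{definition}
A layer is {\em light} in a sequence of questions if it receives at most
$q^{1-\gamma}wr$ of them. For $j<i$, a strategy {\em jumps} over $[j,i]$ if
some initial segment $I$ of its questions has $\mu_j(I)\le1/2$ and
$\mu_i(I)\ge\alpha$, and layer $i$ is light in $I$.
\end{definition}

Thus a jump is substantial work on a correct address before an earlier layer
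has been evaluated.

\begin{lemma}\label{lem.jump}
Given any values of $x_j$ and $x_{i+1}$, a strategy that questions layers
$j,\ldots,i$ jumps over $[j,i]$ with probability at most
$N^{-2}2^{-\gamma s/200}$.
\end{lemma}
\begin{proof}
If there is a jump, then the shortest initial segment with $\mu_i\ge\alpha$
witnesses it. In that segment both $\mu_i$ and $\mu_j$ are at most $1/2$. Fix
all the $x$'s and all layers except $i$, and stop the strategy at the end of
that segment. By Lemma~\ref{lem.blind}, dropping the condition
$f_i(x_i)=x_{i+1}$ lowers the probability of a jump by at most $2^{-s/3}$. In
the same way we then drop the condition on layer $j$.

The resulting experiment can be described as follows. Layers $j,\ldots,i$ are
uniformly random, $x_{j+1}$ is uniform and independent of them, and
$x_i=f_{i-1}(\cdots f_{j+1}(x_{j+1})\cdots)$. The questions of the original
strategy depend only on the layers. Let $I$ be their longest initial segment in
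which layer $i$ is light, and let $A=\{u:\mu_i(I,u)\ge\alpha\}$. A jump implies
$x_i\in A$.

At most $2q^{1-\gamma}w/\alpha$ locks of layer $i$ receive $\alpha r/2$ or more
questions in $I$, and each $u\in A$ selects at least $\alpha w/2$ of these
locks. For uniform $u$, the number selected is a sum of independent indicators
with mean at most $2q^{-\gamma}w/\alpha$. The Chernoff bound gives
\[ \frac{|A|}{|G|}\le
   \left(\frac{4\mathrm{e}\,q^{-\gamma}}{\alpha^2}\right)^{\alpha w/2}
   \le2^{-\gamma s/45}. \]
Let $\kappa$ be the probability, given the layers, that two independent choices
of $x_{j+1}$ lead to the same $x_i$. The two choices coincide with probability
$1/|G|$, and each layer merges two distinct addresses with probability $1/|G|$.
So $\E\kappa\le N/|G|$. By Cauchy--Schwarz,
\[ \Pr[x_i\in A]\le\E\sqrt{|A|\kappa}\le\sqrt N\,2^{-\gamma s/90}. \]
Adding $2\cdot2^{-s/3}$ gives at most $\sqrt N\,2^{-\gamma s/100}$. The claim
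follows from $N^{5/2}\le2^{\gamma s/200}$.
\qed
\end{proof}

\begin{lemma}\label{lem.input}
Put $h=\lceil200(B+3)/(\gamma s)\rceil$. Some input generated as above has
these properties.

(i) The complete run of $M$ has $\mu_j>1/2$ for every $j$.

(ii) Started in its initial configuration, $M$ makes no jump.

(iii) From no configuration within space $S'$ does $M$ or $M^{-1}$ jump over
$h$ pairwise disjoint intervals.
\end{lemma}
\begin{proof}
(i) Fix $j$. The machine always accepts, so we must bound the probability that
it accepts with $\mu_j\le1/2$. By Lemma~\ref{lem.blind}, this is at most
$2^{-s/3}$ plus the probability of acceptance when the condition on layer $j$
is dropped. In that experiment $f_j(x_j)$ is uniform and independent of the
later layers and addresses. Acceptance requires its trajectory to join
$x_{j+1},\ldots,x_{N+1}$. By pairwise independence this has probability at most
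$N/|G|$. So (i) fails with probability at most $N(2^{-s/3}+N2^{-s})=o(1)$.

(ii) and (iii) Fix a strategy and $h$ disjoint intervals $[j,i]$. Condition on
all layers outside these intervals, and on every $x_l$ whose index is in none
of the ranges $j<l\le i$. For each interval, what remains is the tuple of
layers $j,\ldots,i$ and addresses $x_{j+1},\ldots,x_i$. These tuples are
independent. A jump over an interval depends only on its tuple and the
questions put to it. By Lemmas~\ref{lem.product} and~\ref{lem.jump}, all $h$
jumps occur with probability at most $(N^{-2}2^{-\gamma s/200})^h$. There are
at most $N^{2h}$ choices of intervals and $2^{B+1}$ strategies in (iii). So
(iii) fails with probability at most $1/4$. The same estimate, for one strategy
and one interval, shows that (ii) fails with probability $o(1)$.
\qed
\end{proof}

\subsection{From the Computation to a Pebble Game}\label{sect.extract}

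\begin{lemma}\label{lem.extract}
Under the assumptions above, some play of the pebble game reaches node
$\lceil N/4\rceil$ with $O(S'/S)$ pebbles and $O(R)$ moves.
\end{lemma}
\begin{proof}
Take the input of Lemma~\ref{lem.input}, and number the visits of $M$ on it
$1,\ldots,V$, where $V\le Rwr$. By (\ref{eq.par}), at least $N/2$ layers are
light in the whole run. These layers, in order, are the nodes $0,1,\ldots,N'$
of the game, so $N'\ge N/2-1$. From now on $\mu_a$ denotes the work in the
layer of node $a$, and an interval is a set of consecutive visits.

{\em Held nodes.} Say that node $a\ge1$ is {\em held} at visit $t$ if some
interval $I$ containing $t$ has $\mu_a(I)\ge2\alpha$ and $\mu_{a-1}(I)\le1/2$.
Let $\sigma$ be the configuration at the start of visit $t$. From $\sigma$, the
machine $M$ visits the rooms of visits $t,t+1,\ldots,V$, and $M^{-1}$ visits
those of $t,t-1,\ldots,1$. If $a$ is held at $t$, then either the part of $I$
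from $t$ on or the part up to $t$ has $\mu_a\ge\alpha$. So one of the two
machines jumps from the layer of node $a-1$ to that of node $a$. Nodes of equal
parity give disjoint ranges of layers. By Lemma~\ref{lem.input}, fewer than
$4h$ nodes are held at any visit, and no node is held at visit $1$.

{\em Chunks.} For each node $a$, cut the run from left to right into shortest
intervals with $\mu_a\ge2\alpha$, called {\em $a$-chunks}, and a possibly empty
remainder. Each piece of this partition has
$\mu_a\le2\alpha+1/(wr)\le1/10$. Every node has a chunk, by
Lemma~\ref{lem.input}(i). An $a$-chunk contains at least $2\alpha wr$ visits to
the layer of $a$. So the total number $Z$ of chunks is at most $11R$.

{\em Towers.} An $a$-chunk has {\em depth} $0$ if $a=0$ or if it contains at
most one $(a-1)$-chunk. Otherwise link it to an $(a-1)$-chunk of least depth
inside it, and let its depth be one more than the depth of that chunk. An
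$(a-1)$-chunk lies inside at most one $a$-chunk. Hence the links partition the
chunks into {\em towers}
\[ J_a\subseteq J_{a+1}\subseteq\cdots\subseteq J_{a+d}, \]
where $J_{a+i}$ is an $(a+i)$-chunk of depth $i$. We say that this tower has
{\em base} $J_a$ and {\em height} $d$, and {\em covers} nodes $a,\ldots,a+d$. A
chunk of depth at least $d+1$ contains two chunks of the preceding node of
depth at least $d$. So at most $Z2^{-d}$ chunks have depth at least $d$. In
particular, there are at most $Z2^{-d}$ towers of height $d$, and all heights
are at most $\log Z=O(\log n)$.

Order the towers by the first visit of their base, breaking ties arbitrarily.
Let $t_k$ be that visit for tower $k$. It belongs to every chunk of the tower.

{\em Pebble positions.} We define the set $P_k$ of nodes to be pebbled after
tower $k$, for $k\ge0$. For a node $a\ge1$, take the last tower with number at
most $k$ and the first with number greater than $k$ that cover $a-1$. Put $a$
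in $P_k$ if some tower strictly between these two covers $a$. If one of the two
does not exist, the range extends to that end of the list.

Suppose $a\in P_k$. Let $t^-$ and $t^+$ be the visits assigned to the two
bounding towers, using $1$ or $V$ for a missing one. We claim that $a$ is held
throughout $[t^-,t^+]$. The tower between them covers $a$ but not $a-1$, so its
base $J$ is an $a$-chunk of depth $0$, and $J$ intersects $[t^-,t^+]$. Consider
the partition for node $a-1$. Since $J$ contains at most one of its chunks, $J$
meets at most three of its pieces. The bounding towers contain consecutive
$(a-1)$-chunks, so $[t^-,t^+]$ meets at most two pieces. This also holds at the
ends of the list, where it meets only the first chunk, or only the last chunk
and the remainder. Thus the interval $I=J\cup[t^-,t^+]$ has
$\mu_{a-1}(I)\le5/10$ and $\mu_a(I)\ge2\alpha$, which proves the claim.

It follows that $P_0$ is empty, and that all nodes of $P_{k-1}\cup P_k$ are
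held at $t_k$. Hence $|P_{k-1}\cup P_k|<4h$.

{\em Moves.} Let tower $k$ cover $a,\ldots,a+d$. By definition, $P_{k-1}$ and
$P_k$ can differ only at nodes $a+1,\ldots,a+d+1$. Both contain $a$, unless
$a=0$, which is pebbled anyway. Toggle the differing nodes one at a time by
Lemma~\ref{lem.game}(ii), each from the nearest pebble on its left. This takes
at most $3(d+1)^3$ moves and $O(\log\log n)$ auxiliary pebbles. The whole play
has at most
\[ \sum_{d\ge0}3(d+1)^3\,Z2^{-d}=O(R) \]
moves. Some tower covers $N'$. The node of its base gets pebbled, and that node
is at least $N'-\log Z\ge N/4$.

The play uses $4h+O(\log\log n)$ pebbles. By Lemma~\ref{lem.game}(i) this
number is at least $\log(N/4)=\Omega(\log n)$. Since $h=O(S'/S+1)$, it is
therefore $O(S'/S)$.
\qed
\end{proof}

\subsection{Complexity Analysis}\label{sect.analysis}
It remains to choose the parameters. In both parts we take
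$w=\lceil1000S/\log q\rceil$ and $N=\lfloor n/(5\ell qw)\rfloor$. Then
$1000S\le s\le1001S$. The layers occupy at most $4n/5$ squares, so the inputs
are well formed.

\begin{proof}[of Theorem~\ref{theo.lb}]
(i) Use pointer locks with $\gamma=1/2$, $D^3\le q<2D^3$ and $r=q-1$. Since
$D\ge\log n$ and $B,s=O(D)$, Lemma~\ref{lem.lock} applies. From
$\ell qw\le6q^{16}$ we get $N_0=\lceil N/4\rceil\ge n/D^{49}\ge n^{1/50}$. Also
$N\le n\le2^{s/1000}$. Finally $R=O(\tau N)$, while
$q^{1/2}\ge D^{3/2}\ge\tau\log n$. So (\ref{eq.par}) holds, and
Lemma~\ref{lem.extract} gives the play.

(ii) We may assume $\epsilon\le1/2$ and $S'\le S\log n$, so that
$B,s,w=n^{o(1)}$. Use product locks with $\gamma=\epsilon/2$,
$q=\Theta(n^{(1-\gamma)/2})$ and $r=\lfloor q/(3B)\rfloor$. Again
Lemma~\ref{lem.lock} applies. We have
$N=n^{\gamma-o(1)}\le n^{2\gamma}\le2^{\gamma s/500}$. Moreover
\[ R/N=O(\tau q/r)\le n^{1/2-2\gamma+o(1)},\qquad
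   q^{1-\gamma}\ge n^{1/2-\gamma}. \]
So (\ref{eq.par}) holds. Lemmas~\ref{lem.extract} and~\ref{lem.game}(i) give
$S'/S=\Omega(\log N)=\Omega(\log n)$.
\qed
\end{proof}

\begin{corollary}\label{cor.lb}
Every reversible machine that decides $L$ in time $T'=\tau n$ and space $S'$
satisfies
\[ \log(2\tau)\,\log(2+S'/S)=\Omega(\log n)
   \quad\mbox{and}\quad
   T'S'\ge nS\,2^{(2-o(1))\sqrt{\log n}}. \]
\end{corollary}
\begin{proof}
If $D>n^{1/50}$, then $\tau\ge n^{1/100}$ or $S'/S\ge n^{1/101}$, and the first
claim follows. Otherwise, Theorem~\ref{theo.lb}(i) and
Lemma~\ref{lem.game}(iii) with $j=\log\tau+O(1)$ give
\begin{equation}\label{eq.curve}
 \bigl(\log\tau+O(1)\bigr)\bigl(\log(S'/S)+O(1)\bigr)\ge\log n-49\log D-1,
\end{equation}
with both factors positive. This again implies the first claim.

For the second we may assume $\tau S'\le S\,2^{2\sqrt{\log n}}$. Then
$D=n^{o(1)}$, so the right side of (\ref{eq.curve}) is $(1-o(1))\log n$. By the
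inequality of arithmetic and geometric means,
$\log(\tau S'/S)\ge(2-o(1))\sqrt{\log n}$.
\qed
\end{proof}

{\bf Optimality and Tradeoffs:}
Compare these bounds with Bennett's method, that is, Lemma~\ref{lem.bennett}
with $m=S$ and $t=O(S)$. Here $T=\Theta(n)$ and $S=T^{o(1)}$.
\begin{itemize}
\item A large constant $b$ gives time $O(T^{1+\epsilon})$ and space
$O(S\log T)$. So for every fixed $1<c<3/2$, the optimal space for general
reversible simulation in time $T^c$ is $\Theta(S\log T)$.
\item For $1\le k\le\log(T/S)$, the choice $b=\lceil(T/S)^{1/k}\rceil$ gives
time $O(4^kT)$ and space $O(kT^{1/k}S)$. For $k=O(\sqrt{\log T})$,
Corollary~\ref{cor.lb} shows that this time requires space $T^{\Omega(1/k)}S$.
Constant $k$ and $k=\Theta(\log\log T)$ give (c).
\item With $k=\lceil\sqrt{\log T}\rceil$ and the same $b$, we have
$b^k=O(T/S)$. The time is $O(2^kT)$ and the space is $O(k2^kS)$. Hence the
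least product of time and space is $TS\,2^{(2+o(1))\sqrt{\log T}}$. This value,
found by Knill \cite{Kn95} for the pebble game, is thus the optimum over all
reversible machines.
\end{itemize}

\end{document}
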